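\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\hB}{\widehat B}
\newcommand{\tB}{\widetilde B}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
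\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\title{A Cartan criterion for Nichols algebras\\ of self-dual objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a sum of simple objects with Frobenius--Schur indicator $1$ and twist $-1$ in a unitary braided fusion category. We attach to $V$ a real matrix, read off from the action of the braid group on $V^{\otimes3}$, and prove that the Nichols algebra of $V$ is finite-dimensional exactly when this matrix is of finite type. For simple $V$ the condition is a single inequality. The proof of sufficiency combines an action of $\mathfrak{sl}_2$ with the Hodge--Riemann relations for the perverse sheaves of Kapranov and Schechtman. The criterion decides finite-dimensionality for every Yetter--Drinfeld module over a finite Coxeter group. For the reflections of an irreducible Weyl group of rank $l$ and Coxeter number $h$ it reads $h<6$, and the top degree is then $2lh/(6-h)$.
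\end{abstract}

\section{Introduction}

The classification of finite-dimensional pointed Hopf algebras, and of many finite tensor categories, depends on deciding when a Nichols algebra $\cB(V)$ is finite-dimensional. For a Kac--Moody algebra the corresponding question is answered by the principal minors of the Cartan matrix. When $V$ has several simple summands, the Weyl groupoid \cite{AHS} plays a similar role and has led to classification theorems \cite{HV1,HV2}. It gives no information when $V$ is simple.

For simple Yetter--Drinfeld modules there are effective ways to prove that the dimension is \emph{infinite}, notably reduction modulo a prime \cite{HMV,AHV,AAHLRV}. Finiteness has been established one example at a time, often by computer. Heckenberger, Lochmann and Vendramin \cite{HLV} observed that the known examples have many cubic relations. This suggests that the answer might be visible in degree three.

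The standard test case is the set $T$ of reflections of a finite Coxeter group, with the cocycle $q^+$ studied in \cite{FK,MS,Bazlov}. Carnovale and Maret \cite{CM} proved that $q^+$ is twist equivalent to the constant cocycle $q^-=-1$, and reduced the dimension problem for $\cB(T,q^\pm)$ to type $A_5$. That case was settled in \cite{AAHLRV}; see also \cite{Zhang} for the quadratic cover. Thus the irreducible groups giving a finite-dimensional algebra are those of type $A_1,\dots,A_4$ and $B_2$. The list comes from several unrelated arguments, and finiteness in type $A_4$ from a machine computation. Carnovale and Maret proposed to study these algebras through the equivalence of Kapranov and Schechtman \cite{KS}, under which Nichols algebras become intersection cohomology sheaves.

Here we use that equivalence to prove a general finiteness theorem. We work in a unitary braided fusion category, such as the category of Yetter--Drinfeld modules over a finite group, possibly twisted by a $3$-cocycle. We assume that the simple summands of $V$ are self-dual, with indicator $1$ and twist $-1$. Suppose first that $V$ is simple, with coevaluation $u$. Let $p\in[0,1]$ be the squared cosine of the angle between $u\otimes\id$ and the braid invariants in $\Hom(V,V^{\otimes3})$, for the braiding multiplied by $-1$. We prove that
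\[
\dim\cB(V)<\infty\quad\Longleftrightarrow\quad p>\tfrac13 .
\]
For general $V$ the number $3p-1$ is replaced by a matrix, whose principal minors must be positive (Theorem \ref{main}). The proof uses no classification and no computer.

Over a finite Coxeter group the assumptions cost nothing, so the theorem applies to every Yetter--Drinfeld module. For reflections it identifies the list above with the Weyl groups of Coxeter number less than $6$. The theorem does not cover objects that are not self-dual, and it says nothing about growth or relations in the infinite-dimensional case.

Necessity of the condition is a short trace computation, and the substance of the theorem is sufficiency. The quadratic relation $u$ gives a derivation and a coderivation of $\cB(V)$, in the way that divided powers give derivations of quantum groups at roots of unity \cite{DK}. These induce an action of $\mathfrak{sl}_2$ on multiplicity spaces in tensor products of simple modules. Hodge theory makes the action unitary for the compact real form, which bounds its weights. It follows that the simple modules are finite-dimensional, and a positive trace on a deformation of $\cB(V)$ then bounds the degree of $\cB(V)$ itself. The description of tensor products by nearby cycles is modelled on \cite{BFS}, and the use of Hodge theory on \cite{BB,DV}. The trace comes from a central limit argument familiar in quantum probability \cite{Sch,GKL}.

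In \S\ref{basic} we fix notation, recall the geometric input and state the theorem. The proof occupies \S\ref{proof}; its geometric core is \S\ref{hodge}. In \S\ref{appl} we give the applications.

\section{Basic Notions}\label{basic}

\subsection{Braided categories and Nichols algebras}

Throughout, $\cC$ is a strict unitary braided fusion category, with unit $\one$, unitary braiding $c$ and adjoints $\varphi^\dagger$. Traces and dimensions refer to the positive spherical structure, so the Hom spaces are Hilbert spaces. We write $c_k$ for the braiding of the tensor factors $k$ and $k+1$, and put $\varphi^{(2)}=\varphi\otimes\id+\id\otimes\varphi$. Formulas with elements abbreviate string diagrams. In the diagram of $c$, the strand moving to the left passes underneath.

All Hopf algebras $A$ are $\mathbb N$-graded and connected, with structure maps $m,\Delta,\varepsilon,S$. The components of $\Delta$ are $\Delta_{i,j}$, convolution is $*$, and $A\otimes A$ has the braided algebra structure. The Nichols algebra $\cB(V)$ is the image of the quantum symmetrizer from the tensor algebra $T(V)$ to the cotensor coalgebra $T^c(V)$. It is generated by $V$, and its primitive part is $V$. This definition is unchanged when all arrows are reversed.

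\subsection{Modules}

By a \emph{module} over $A$ we mean an $\mathbb N$-graded left Yetter--Drinfeld module with homogeneous components in $\cC$. We call the degree in a module its \emph{depth}. Modules form a braided category, in which the finite-dimensional objects have duals up to a shift of depth. A Hopf algebra $R$ in this category has a biproduct $R\#A$. We refer to \cite{Bes} for these constructions.

The \emph{singular part} of a module $N$ is its object of coinvariants, and its \emph{top} is $\overline N=N/A_+N$. Let $X\in\cC$ be simple, and suppose that a module is generated by $X$ in depth $0$ and has singular part $X$. Such a module is simple. It is also unique: given two, the submodule of their sum generated by the diagonal copy of $X$ maps isomorphically to both. For $A=\cB(V)$ we denote it by $L(X)$. It is the part linear in $X$ of the right coinvariants of $\cB(V\oplus X)\to\cB(V)$, with the adjoint action. If $c^2=\id$ on $V\otimes X$, then $L(X)=X$.

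\subsection{Factorizable sheaves and Hodge modules}\label{sheaves}

In any $\C$-linear abelian braided category with biexact tensor product, connected graded Hopf algebras $A$ are equivalent to factorizable systems $(\cL_n(A))_n$ of perverse sheaves on the spaces $\Sym^n\C$, with values in that category \cite[\S3.3]{KS}. Factorizability means that on divisors lying in disjoint discs the sheaf is an external product, and that moving the discs acts through the braiding. On multiplicity-free divisors, $\cL_n(A)$ is the local system defined by $-c$ on $A_1^{\otimes n}$. We use two further properties of the construction.

\begin{itemize}
\item[(K1)] The objects $A_{n_1}\otimes\dots\otimes A_{n_k}$ with $\sum n_i=n$ are the values on $\cL_n(A)$ of a jointly faithful family of exact functors.
\item[(K2)] The stalk at a divisor $\sum n_iz_i$ is the tensor product of the degree $n_i$ parts of the bar complex of $A$. Dually, the costalks are computed by the cobar complex.
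\end{itemize}

By (K2), a simple quotient of $\cL_n(A)$ can have generic point $\sum n_iz_i$ only if $A_+/A_+^2$ is nonzero in every degree $n_i$. Moreover, the largest quotient supported on the divisors $nz$ has fibre $(A_+/A_+^2)_n$. The same holds for subsheaves, with primitives in place of $A_+/A_+^2$.

Modules give sheaves with a marked point. Place the depth $n$ part of a module $N$ in degree $a+n$, where the auxiliary integer $a$ exceeds all depths under consideration. The part of $\cL_{a+n}(T(N)\#A)$ linear in $N$ is supported on the divisors $aw+\mathfrak d$ with $\mathfrak d\in\Sym^n\C$, and such a divisor determines $(w,\mathfrak d)$. Setting $w=0$ we obtain a perverse sheaf $\cL_A(N)_n$ on $\Sym^n\C$. It is exact in $N$ by (K1).

For two modules $N,N'$ we use auxiliary degrees $a'\gg a\gg n$. The part of the sheaf of $T(N\oplus N')\#A$ linear in both then has two marked points, which we put at $w$ and $0$. Let $\cF_A(N,N')$ be its restriction to $w\neq0$, and let $\Psi$ denote perverse nearby cycles along $w=0$.

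\begin{lem}\label{fusion}
There is an isomorphism $\Psi\cF_A(N,N')\simeq\cL_A(N\otimes N')$, natural in $A$, $N$ and $N'$. For a suitable orientation, the monodromy corresponds to the double braiding of the modules $N$ and $N'$.
\end{lem}

\begin{proof}
Let $j$ be the inclusion of $\{w\ne0\}$ and put $N''=N\oplus N'$. The resolution $0\to T(N'')\otimes N''\to T(N'')\to\one\to0$ shows that $\Tor^{T(N'')\#A}(\one,\one)$ has degree at most one in $N''$. By (K2), the bilinear part of the sheaf of $T(N'')\#A$ is $j_!\cF_A$. Dually, $T^c(N'')\#A$ gives $j_*\cF_A$. The bilinear part of the kernel of $T(N'')\to T^c(N'')$ is primitive, and is isomorphic to the submodule of $N\otimes N'$ fixed by the double braiding. By (K1), $\cL_A$ takes this module to $\ker(j_!\cF_A\to j_*\cF_A)$, which is the part of $\Psi\cF_A$ fixed by the monodromy.

Now let $J$ be a finite-dimensional vector space with an automorphism $g$. Replace $N$ by $N\otimes J$ and multiply its double braiding with $N'$ by $g$. This takes place in the category of Yetter--Drinfeld modules over $\Z$ in $\cC$, to which \cite{KS} applies. By factorization, $\cF_A$ gets tensored with the local system $(J,g)$ on $\{w\neq0\}$. So the fixed parts of $\cL_A(N\otimes N')\otimes J$ and $\Psi\cF_A\otimes J$ agree, naturally in $(J,g)$. Taking for $J$ a sufficiently large quotient of $\C[g^{\pm1}]$ proves the claim.
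\end{proof}

Consider an object with an automorphism. On a generalized eigenspace let $\mathsf n$ be the logarithm of the unipotent part. We call the subquotients
\[
\ker\mathsf n^{k+1}/(\ker\mathsf n^{k}+\mathsf n\ker\mathsf n^{k+2}),\qquad k\geq0,
\]
the \emph{layers} of the object. They are the primitive parts of the monodromy filtration. In the Grothendieck group, the object is the sum of its layers with multiplicities $k+1$.

Applying $\Hom(Z,-)$ for each simple $Z$ turns a $\cC$-valued sheaf into a finite family of ordinary ones. To these we apply Saito's theory \cite{Sa1,Sa2}, with complex coefficients and Hermitian duality as in \cite[\S7, Appendix A]{DV}. The local monodromies of our local systems have finite order, by Vafa's theorem \cite[\S8.18]{EGNO}. We use the following facts.

\begin{itemize}
\item[(H1)] The intermediate extension of such a unitary local system is a polarized Hodge module. Polarized Hodge modules are semisimple as perverse sheaves, and their summands supported at a point are polarized Hodge structures.
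\item[(H2)] Extensions from open sets, residues, external products, nearby cycles, and the largest subsheaf or quotient supported on a closed subvariety lift to mixed Hodge modules. They are compatible with Hermitian duality, up to Tate twists.
\item[(H3)] The layers of the nearby cycles of a polarized Hodge module are polarized Hodge modules, for the pairings induced by $\langle\,\cdot\,,\mathsf n^k\,\cdot\,\rangle$ with the standard normalization.
\end{itemize}

\subsection{The criterion}

\begin{defi}
A simple object $X$ is \emph{fermionic} if there is $u_X\colon\one\to X\otimes X$ with
\[
c\,u_X=-u_X,\qquad (u_X^\dagger\otimes\id)(\id\otimes u_X)=\id_X=(\id\otimes u_X^\dagger)(u_X\otimes\id).
\]
Equivalently, $X$ has Frobenius--Schur indicator $1$ and twist $-1$.
\end{defi}

Let $V=\bigoplus_{i\in I}V_i$ be a finite orthogonal sum of fermionic simple objects. Put $u_i=u_{V_i}$ and $d_i=\dim V_i=u_i^\dagger u_i$. The braid group on three strands acts on $V^{\otimes3}$ by $\sigma_1=-c_1$ and $\sigma_2=-c_2$. Let $P$ be the orthogonal projection onto the fixed subobject. Define a real matrix $C(V)=(a_{ij})_{i,j\in I}$ by
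\begin{equation}\label{matrix}
a_{ij}\id_{V_j}=(u_i^\dagger\otimes\id_{V_j})\,(3P-\id)\,(u_i\otimes\id_{V_j}).
\end{equation}
We shall see in Lemma \ref{sign} that $a_{ij}\leq0$ for $i\neq j$. For a real matrix with this sign pattern, the following are equivalent \cite[Chapter 6]{BP}: all principal minors are positive; some vector with positive entries is sent to a vector with positive entries; the inverse exists and has nonnegative entries. We then say that the matrix is \emph{of finite type}.

\begin{thm}\label{main}
The Nichols algebra $\cB(V)$ is finite-dimensional if and only if $C(V)$ is of finite type. In that case its top multidegree $(n_j)_{j\in I}$ is the solution of $\sum_ja_{ij}n_j=2d_i$.
\end{thm}

If $V$ is simple, then $C(V)=(3p(V)-1)\dim V$, where
\[
p(V)=\|P(u_V\otimes\id)\|^2/\|u_V\otimes\id\|^2 .
\]
So the condition is $p(V)>1/3$, and the top degree is $2/(3p(V)-1)$.

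\section{Proof of Theorem \ref{main}}\label{proof}

We write $B=\cB(V)$. Passing to $(\Z/2)^I$-graded objects of $\cC$, with $V_i$ in the $i$-th basic degree, we may assume that the $V_i$ are pairwise non-isomorphic. Fix numbers $b_i\geq0$, not all zero, and put $u=\sum_i\sqrt{b_i}\,u_i$.

\subsection{A derivation and a coderivation}

Let $X$ be simple or zero. On $V\oplus X$ consider the morphisms $\alpha=u\otimes\id$ and $\beta=\id\otimes u$, with values in $(V\oplus X)^{\otimes3}$. Define $\sigma_k$ and $P$ there as before, and put
\[
\omega=\sigma_1\sigma_2\sigma_1,\qquad\rho=\sigma_2\sigma_1,\qquad\nu=1+\rho+\rho^2 .
\]
From $cu=-u$ and naturality of the braiding we get
\begin{equation}\label{rel}
\sigma_1\alpha=\alpha=\sigma_2\sigma_1\beta,\qquad \sigma_2\beta=\beta=\sigma_1\sigma_2\alpha .
\end{equation}
Hence $\omega$ exchanges $\alpha$ and $\beta$, and $\nu\alpha=\alpha+\beta+\sigma_2\alpha$. Set
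\[
K=\alpha^\dagger(3P-1)\alpha,\qquad \pi=\beta^\dagger\alpha=\alpha^\dagger\sigma_2\alpha=\beta^\dagger\sigma_1\beta .
\]
Both are scalar on each simple summand. On $V_j$ we have $K=\sum_ib_ia_{ij}$ and $\pi=b_j$. On $X$ we have $\pi=0$, and we write $K=-\lambda(X)$.

\begin{lem}\label{sign}
We have $\lambda(X)\geq0$, and $a_{ij}\leq0$ for $i\neq j$. If all $b_i$ are positive and $\lambda(X)=0$, then $L(X)=X$.
\end{lem}

\begin{proof}
Restrict everything to $X$. Then $\alpha$, $\rho\alpha$ and $\rho^2\alpha$ are orthogonal, because $X$ occupies three different positions. So $9\|P\alpha\|^2=\|P\nu\alpha\|^2\leq3\|\alpha\|^2$, that is, $\lambda(X)\ge0$. The same argument applies to $u_i$ and $V_j$. Equality forces $\sigma_1\nu\alpha=\nu\alpha$, hence $\sigma_1^2\beta=\beta$. When all $b_i$ are positive this gives $c^2=\id$ on $X\otimes V$.
\end{proof}

\begin{lem}\label{cubic}
The span of the braid group orbit of $\alpha$ contains an element $\eta$ with $\omega\eta=-\eta$ and $\nu\eta=3P\alpha-\nu\alpha$. In the tensor algebra it satisfies
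\begin{equation}\label{deta}
\Delta_{2,1}\eta=-\sigma_2\alpha-\beta+(3P-1)\alpha,\qquad
\Delta_{1,2}\eta=\sigma_1\beta+\alpha-(3P-1)\beta .
\end{equation}
\end{lem}

\begin{proof}
The central element $\omega^2=\rho^3$ fixes $\alpha$, so it is trivial on the span. There $\nu/3$ is the orthogonal projection onto the $\rho$-fixed vectors. A $\rho$-fixed vector is orthogonal to $\nu\ker(1+\omega)$ exactly when it is also $\omega$-fixed, that is, braid invariant. Since $3P\alpha-\nu\alpha$ is $\rho$-fixed and orthogonal to the braid invariants, $\eta$ exists.

Now $\Delta_{2,1}=1-\sigma_2+\rho$, and $\sigma_2=\rho^2\omega$ on the span, so $\Delta_{2,1}\eta=\nu\eta$. The second formula follows from $\Delta_{1,2}=\omega\Delta_{2,1}\omega^{-1}$.
\end{proof}

\begin{prop}\label{ef}
The algebra $\cB(V\oplus X)$ has a derivation $e$ of degree $2$, equal to $\eta$ on generators, and a coderivation $f$ of degree $-2$, such that
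\begin{align}
\Delta e&=e^{(2)}\Delta+[u,\Delta(\,\cdot\,)],\label{E}\\
fm&=mf^{(2)}+u^\dagger*m-m*u^\dagger .\label{F}
\end{align}
Here $u^\dagger$ is extended by zero outside $V\otimes V$. Both operators are unique.
\end{prop}

\begin{proof}
Extend $\eta$ to a derivation $e$ of the tensor algebra, and project both sides of \eqref{E} to $\cB(V\oplus X)^{\otimes2}$. They become derivations along the same algebra map. On a generator $x$ we have $[u,x\otimes1]=-(\sigma_2\alpha+\beta)x$ and $[u,1\otimes x]=(\alpha+\sigma_1\beta)x$. The remaining terms of \eqref{deta} are fixed by $\sigma_1$ and $\sigma_2$ respectively, so they vanish by the quadratic relations. Hence the two derivations agree.

By induction on the degree, $e$ therefore sends each relation of the Nichols algebra to a primitive element of degree greater than one, which is zero. So $e$ descends. Two solutions differ on generators by primitives of degree $3$, whence uniqueness. Reversing all arrows, with $u^\dagger$ in place of $u$, gives $f$.
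\end{proof}

Let $A$ be a Hopf algebra with $B$ as a retract. Denote by $\partial\colon A\to V\otimes A$ and $\partial'\colon A\to A\otimes V$ the corresponding components of $\Delta$, and put
\[
D=m(1+c^{-1})(\pi\otimes\id)\partial+m(1+c^{-1})(\id\otimes\pi)\partial' .
\]

\begin{lem}\label{comm}
Let $e$ be a derivation and $f$ a coderivation of $A$ satisfying \eqref{E} and \eqref{F}, and suppose that the retraction to $B$ commutes with them. Then $[f,e]+D$ is a derivation. For $A=\cB(V\oplus X)$ it equals $2K$ on generators.
\end{lem}

\begin{proof}
Write $\mathsf d\varphi=\varphi m-m\varphi^{(2)}$. Then $\mathsf d[f,e]=\Gamma e^{(2)}-e\Gamma$, where $\Gamma=u^\dagger*m-m*u^\dagger$. We have $u^\dagger*m=(u^\dagger\otimes m)c_2(\partial\otimes\partial)$, and \eqref{E} gives
\[
\partial e-(\id\otimes e)\partial=(\id\otimes m)(u\otimes\id)-(\id\otimes m)c_1(\id\otimes u).
\]
Evaluate the contribution of $u^\dagger*m$ on $a\otimes b$, writing $\partial a=x\otimes a'$ and $\partial b=v\otimes b'$. When $e$ acts on $a$, the cup and the cap form the curl $\alpha^\dagger c_2\alpha=-\pi$. When $e$ acts on $b$, they form the zigzag $\pi$. The result is
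\[
-\pi(v)\,a\,b'+a\,\pi(v)\,b'+a'\,\pi(x)\,b-a'\,b\,\pi(x),
\]
where $v$ and $x$ always pass underneath. This is $-\mathsf d$ of the first half of $D$. Reversing the order of tensor factors exchanges the two terms of $\Gamma$ and changes the sign of the commutator in \eqref{E}. So the contribution of $-m*u^\dagger$ is $-\mathsf d$ of the second half. Thus $\mathsf d([f,e]+D)=0$.

On words of length three, \eqref{F} and \eqref{rel} give $f=\beta^\dagger\sigma_1-\alpha^\dagger\sigma_2=\alpha^\dagger\nu(1-\omega)$. Therefore $f\eta=2\alpha^\dagger\nu\eta=2K-4\pi$. On generators $f=0$ and $D=4\pi$.
\end{proof}

\subsection{Necessity and the top degree}

Assume that $\dim B<\infty$, and take $u=u_i$. On $V\otimes B$ we have $\partial m=\id+(\id\otimes m)c_1(\id\otimes\partial)$. Compress this to $V_i\otimes B$ and take traces. Since the twist of $V_i$ is $-1$, we obtain
\[
\tr\big(m(\pi\otimes\id)\partial\big)=d_i\dim B-\tr\big(m(\pi\otimes\id)\partial\big).
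\]
The same computation applies with $mc^{-1}$ and $c_1^{-1}$ in place of $m$ and $c_1$, and to the mirror images. So each of the four summands of $D$ has trace $\frac12d_i\dim B$.

A finite Hopf algebra is Frobenius \cite{Tak}, so the multigraded dimension of $B$ is symmetric about $(n_j/2)_j$. Lemma \ref{comm} now gives
\[
0=\tr[f,e]=\Big(\sum_ja_{ij}n_j-2d_i\Big)\dim B .
\]
This is the formula for the top degree. As all $n_j$ and $d_i$ are positive, $C(V)$ is of finite type.

\medskip
\emph{For the rest of \S\ref{proof} we assume that $C(V)$ is of finite type.} We choose the $b_i>0$ so that $\sum_ib_ia_{ij}=1$ for all $j$. Thus $K=\id$ on $V$.

\subsection{Two extensions and an action of $\mathfrak{sl}_2$}

Adjoin to $B$ a copy $y$ of $\one$ in degree $2$, with
\[
yb-by=e(b),\qquad\Delta y=y\otimes1+u+1\otimes y .
\]
By \eqref{E}, the Ore extension $\hB=B[y]$ is a Hopf algebra. Its primitive part is $V$. Indeed, filtering by powers of $y$ shows that any further primitive would have the form $y+b$ with $u=-(1+c)b$. This is impossible, because $\ker(1+c)$ is orthogonal to $\im(1+c)$.

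Reversing all arrows gives a Hopf algebra $\tB$ with the following properties; compare the distinguished pre-Nichols algebras of \cite{Ang}.
\begin{itemize}
\item It is generated by $V$. Its primitive part is $V\oplus\C r$, where $r$ is a central copy of $\one$ in degree $2$.
\item It is free over $\C[r]$, with $\tB/(r)=B$, and its coinvariants over $B$ are $\C[r]$.
\item There is $\phi\colon\tB\to\one$, supported in degree $2$, with $\phi(r)=1$ and $\phi m=u^\dagger$ on $V\otimes V$. The operator $\phi*\id-\id*\phi$ induces $f$ on $B$.
\end{itemize}
In particular, $m=r\,u^\dagger$ on $\ker(1+c)\subset V\otimes V$.

\begin{defi}
A module $N$ over $B$ is \emph{balanced} if it is endowed with an extension of its action making it a module over $\hB$, and with a lift of its coaction making it a module over $\tB$.
\end{defi}

These structures are determined by the action of $y$ and by the operator $y'$ obtained by applying $\phi$ to the coaction. The conditions on $y$ and $y'$ are affine linear, and two choices differ by an endomorphism of the $B$-module $N$. Tensor products of balanced modules are balanced. The braiding is the same over $\tB$, $B$ and $\hB$, so it respects balanced structures.

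The two constructions apply equally to $\cB(V\oplus X)$. They do not change the coinvariants, as one sees by comparing dimensions. Hence $L(X)$ is balanced.

For balanced $N$, the operators $[y,\,\cdot\,]$ on $T(N)\#\hB$ and $\phi*\id-\id*\phi$ on $T(N)\#\tB$ induce operators $e,f$ on $T(N)\#B$ as in Lemma \ref{comm}. On $N\otimes B$ they equal $y\otimes\id$ and $y'\otimes\id$, plus terms that involve only the structure over $B$. We say that $N$ has \emph{level} $\lambda$ if
\[
[f,e]+D=2(\deg-\lambda)\quad\text{on }N\otimes B .
\]
By Lemma \ref{comm}, $L(X)$ has level $\lambda(X)$, and levels add under tensor products. They clearly pass to balanced subquotients.

Suppose that $N$ has level $\lambda$ and is semisimple over $B$. Write $N=\bigoplus_ZL(Z)\otimes M^Z$ with graded vector spaces $M^Z$. On each summand $y$ and $y'$ differ from the operators of $L(Z)$ by $\id\otimes\be$ and $\id\otimes\bff$, where $\be$ and $\bff$ have degrees $2$ and $-2$. Comparing levels gives
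\begin{equation}\label{sl2}
[\bff,\be]=2\big(n+\lambda(Z)-\lambda\big)\quad\text{on }M^Z_n .
\end{equation}

\subsection{Unitarity}\label{hodge}

\begin{prop}\label{unitary}
Let $X,Y$ be simple, and let $Q$ be a layer of $L(X)\otimes L(Y)$ for the double braiding. Then $Q$ is semisimple over $B$. Each multiplicity space $M=M^Z$ has a positive definite Hermitian form for which the $M_n$ are orthogonal and $\bff=-\be^\dagger$.
\end{prop}

\begin{proof}
If $\lambda$ vanishes on all simple objects, this is trivial by Lemma \ref{sign}. We assume that it does not.

\smallskip
\emph{Step 1: Hodge modules.} For $A=\tB,B,\hB$ put $\cF_A=\cF_A(L(X),L(Y))$. There are maps $\cF_{\tB}\to\cF_B\to\cF_{\hB}$. Let $j$ be the inclusion of the open set where all points, marked or not, are distinct. There the three sheaves are the same unitary local system $\cV$.

Over each of the three algebras, $L(X)$ and $L(Y)$ have their tops and singular parts in depth $0$. So (K2) gives $\cF_B=j_{!*}\cV$. It also shows that $\cF_{\hB}$ and $\cF_{\tB}$ are intermediate extensions from the larger open set $O$ where the only coincidences are between pairs of unmarked points.

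In $O$ the boundary has normal crossings, and factorization reduces the description of the sheaves to degree $2$. Put $R=\ker(1+c)\cap\ker u^\dagger\subset V\otimes V$. Then
\[
\hB_2=\im(1+c)\oplus\im u\subset T^c(V)_2,\qquad \tB_2=T(V)_2/R .
\]
Along a branch of the boundary, the residue of $j_*\cV$ takes values in $\ker(1+c)=\im u\oplus R$ on the colliding pair. Thus $\cF_{\hB}|_O$ is the kernel of the $R$-component of the residue, and $\cF_{\tB}|_O$ is the cokernel of the Hermitian dual map into $j_!\cV$. By (H1) and (H2), $\cF_{\hB}$ and $\cF_{\tB}$ are mutually dual mixed Hodge modules, compatibly with the polarization of $\cF_B$.

Now take nearby cycles and layers. By Lemma \ref{fusion} and (H3), the maps
\[
\cL_{\tB}(Q)_n\longrightarrow\cL_B(Q)_n\longrightarrow\cL_{\hB}(Q)_n
\]
are morphisms of mixed Hodge modules, and the middle term is polarized. The outer terms, and the two maps, are mutually dual up to a Tate twist.

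\smallskip
\emph{Step 2: semisimplicity.} The sheaf $\cL_B(Q)_n$ is semisimple. So its largest subsheaf supported at the origin maps isomorphically to its largest quotient supported there. By (K2), the singular part of $Q$ maps isomorphically to its top. Hence the singular part generates $Q$, and each of its simple summands $Z$ generates a copy of $L(Z)$. This proves that $Q$ is semisimple. Moreover $M_n=\Hom(Z,\overline Q_n)$ is a polarized Hodge structure.

\smallskip
\emph{Step 3: $\be$ and $\bff$ as extension classes.} Fix $n$. In $\Sym^{n+2}\C$ let $\Sigma$ be the plane of divisors containing $0$ at least $n$ times, and let $\Lambda\subset\Sigma$ be the line of divisors $n\cdot0+2z$. Take the largest subsheaf of $\cL_{\hB}(Q)_{n+2}$ supported on $\Sigma$, and let $\cE$ be its largest quotient supported on $\Lambda$. Define a subquotient $\cE'$ of $\cL_{\tB}(Q)_{n+2}$ dually. These are mutually dual mixed Hodge modules.

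To compute $\cE$, let $Q'\subset Q$ be the $B$-submodule generated by the singular part of depth at least $n$. It is stable under $y$. By (K2), $\cL_{\hB}(Q')_{n+2}$ is supported on $\Sigma$, whereas $\cL_{\hB}(Q/Q')_{n+2}$ has no subsheaf supported there. So the former is the largest subsheaf in question.

Killing $V$ gives a Hopf algebra map
\[
T(Q')\#\hB\longrightarrow T(Q'/VQ')\#\C[y],
\]
where $y$ acts on $Q'/VQ'$ through $\be$. By (K1), it induces in depth $n+2$ a surjection of sheaves with the same kernel as the map from $\cL_B(Q')_{n+2}$ to its summand at the origin. This kernel has no composition factor supported on $\Lambda$. Hence $\cE=\cL_{\C[y]}(Q'/VQ')_{n+2}$. Its $Z$-component is an extension
\[
0\longrightarrow\delta_0\otimes M_{n+2}\longrightarrow\Hom(Z,\cE)\longrightarrow\C_\Lambda[1]\otimes M_n\longrightarrow0,
\]
where $\delta_0$ is the skyscraper sheaf. The class of this extension is a linear map $M_n\to M_{n+2}$.

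The construction of $\cL_{\C[y]}$ braids $Z$ only with the unit object. So the class depends only on the graded $\C[\be]$-module $M_{\geq n}$, naturally, and not on $Z$. Evaluating on the free module shows that it equals $\gamma_1\be$ for a scalar $\gamma_1$. This scalar is nonzero: when $\be$ is bijective, (K2) excludes a quotient at the origin. With the arrows reversed, the $Z$-component of $\cE'$ is an extension of $\delta_0\otimes M_{n+2}$ by $\C_\Lambda[1]\otimes M_n$, with class $\gamma_2\bff$ and $\gamma_2\neq0$. The scalars $\gamma_1,\gamma_2$ can depend only on the total degree $a+a'+n$ in the notation of \S\ref{sheaves}.

\smallskip
\emph{Step 4: the sign.} By Step 1, the duality between $\cE$ and $\cE'$ pairs the two copies of $M_{n+2}$ by the polarization. Near a point of $\Lambda$ other than the origin, the sheaves of Step 1 are external products of those in depth $n$ with $\cL_2(A)$. This decomposition respects the Hodge structures and the pairings: it does so for $\cF_A$, and nearby cycles affect only the first factor.

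Consequently the Hodge structure on $M_n$ inside $\cE$ is a Tate twist of the one in Step 2. The two copies of $\C_\Lambda[1]\otimes M_n$ are paired by its polarization, times a constant determined by $\cL_2(\hB)$ and $\cL_2(\tB)$.

The class of an extension of mixed Hodge modules is a morphism of Hodge structures. So $\be$ is such a morphism, up to a Tate twist, and commutes with the Weil operators. The class of the dual extension is a fixed multiple of its adjoint. For the positive definite Hodge metrics we thus obtain
\[
\bff=\gamma\,\be^\dagger\colon M_{n+2}\longrightarrow M_n ,
\]
where $\gamma\neq0$ may depend on $a+a'+n$, but not otherwise on $n$, $X$, $Y$, $Z$ or the layer.

It remains to evaluate $\gamma$ in one case. Choose a simple $X_0$ with $\lambda(X_0)>0$, and consider $L(X_0)\otimes L(X_0^*)$ with auxiliary degrees $a$ and $a'+n$. The copy of $\one$ in depth $0$ lies in one of its layers. There \eqref{sl2} gives
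\[
\gamma\,\be^\dagger\be=\bff\be=-2\big(\lambda(X_0)+\lambda(X_0^*)\big)<0 .
\]
Hence $\gamma<0$. Rescaling the metrics on the spaces $M_n$ successively makes $\gamma=-1$.
\end{proof}

\subsection{The simple modules are finite-dimensional}

\begin{prop}\label{finite}
For every simple $X$, the module $L(X)$ vanishes in depths greater than $2\lambda(X)$.
\end{prop}

\begin{proof}
Keep the notation of Proposition \ref{unitary}, and put $n_0=\lambda(X)+\lambda(Y)-\lambda(Z)$. The space $M$ is spanned by the vectors $\be^kv$ with $v\in M_n$ and $\bff v=0$. By \eqref{sl2},
\[
\|\be^{k+1}v\|^2=2(k+1)(n_0-n-k)\,\|\be^kv\|^2 .
\]
Positivity forces such a string to end at $k=n_0-n$, in depth $2n_0-n$. So $M$ vanishes in depths greater than $2n_0$, for every layer.

Let $H_X(t)=\sum_n\dim L(X)_n\,t^n$, which converges near $0$. Summing over the layers, we find
\begin{equation}\label{fus}
H_XH_Y=\sum_Z\mu_{XY}^Z(t)\,H_Z,\qquad \deg\mu_{XY}^Z\leq2\big(\lambda(X)+\lambda(Y)-\lambda(Z)\big).
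\end{equation}
Here the $\mu_{XY}^Z$ are polynomials with nonnegative coefficients, and their constant terms are the fusion coefficients of $\cC$. In particular, the matrix $\big(\sum_X\mu_{XY}^Z(t)\big)_{Y,Z}$ has positive entries for all $t\geq0$. Its Perron--Frobenius eigenvalue is simple, hence analytic on $[0,\infty)$, and it grows at most polynomially.

For small $t\geq0$, equation \eqref{fus} exhibits $(H_Z(t))_Z$ as a positive eigenvector, so this eigenvalue is $H=\sum_XH_X$. By Pringsheim's theorem the series $H$ converges everywhere. Its coefficients are nonnegative and its growth is polynomial, so it is a polynomial.

Finally, choose $X$ for which $\epsilon=\deg H_X-2\lambda(X)$ is largest. Comparing degrees in \eqref{fus} with $Y=X$ gives $2\epsilon\leq\epsilon$.
\end{proof}

\subsection{The skew derivation becomes inner}

Put $u_0=\sum_iu_i$.

\begin{prop}\label{inner}
There is a morphism $z\colon V\to\tB$ such that $m(1-c)(\id\otimes z)=u_0^\dagger$, as morphisms $V\otimes V\to\tB/(r-1)$.
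\end{prop}

\begin{proof}
Regard $\tB$ as a module over itself, with the adjoint action and the coaction $\Delta$. The singular part of $\tB/\C[r]$ is $V$. Indeed, a singular element of degree at least $2$ is killed by $\partial'$, so it is coinvariant over $B$ and lies in $\C[r]$.

Fix $j$, and put $F=\ad(\tB)V_j$ and $\lambda=\lambda(V_j)$. By the uniqueness of simple modules,
\begin{equation}\label{FL}
F/(F\cap\C[r])\simeq L(V_j)
\end{equation}
as modules over $\tB$, with degree $n+1$ corresponding to depth $n$. By Proposition \ref{finite}, $F_n\subset\C[r]$ for $n>2\lambda+1$. Since $\ad V$ kills $\C[r]$, the object $F$ is finite-dimensional. It contains $r$, because $m(1-c)u_j=2(u^\dagger u_j)r$. We shall show that it contains $r^{\lambda+1}$.

\smallskip
\emph{A raising operator.} In $\tB\otimes\tB$ the last terms of \eqref{deta} are $r\otimes x$ and $-x\otimes r$, since $K=\id$. As $\tB$ has no primitives in degree greater than $2$, the proof of Proposition \ref{ef} gives a derivation $\tilde e$ of $\tB$, equal to $\eta$ on $V$, with
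\begin{equation}\label{Et}
\Delta\tilde e=\tilde e^{(2)}\Delta+[u,\Delta(\,\cdot\,)]+(r\otimes\deg-\deg\otimes\, r)\Delta .
\end{equation}
This shows that $\tilde e(r)$ is primitive, hence zero. The antipode acts as $\omega$ on words of length three, so $S\tilde e=\tilde eS$.

The algebra $\tB\otimes\tB$ acts on $\tB$ by $(b\otimes b')\cdot a=b\,a\,S(b')$, where $b'$ passes over $a$. The element $\Delta b$ acts as $\ad b$. Let $U$ be the action of $u$. Applying \eqref{Et} to $x\in V$ gives $\ad(\tilde ex)=[\tilde e+U,\ad x]+r\ad x$. Hence the operator
\[
G=\tilde e+U+r\,(\deg+u^\dagger u-2\lambda-2)
\]
satisfies $[G,\ad x]=\ad(\tilde ex)$. Since $U(r^k)=-(u^\dagger u)r^{k+1}$, we also have
\begin{equation}\label{Gr}
G(r^k)=2(k-\lambda-1)\,r^{k+1}.
\end{equation}

\smallskip
\emph{The operator $G$ preserves $F$.} It suffices to prove that $G(V_j)\subset F$. Let $X$ be a second copy of $V_j$, and work in the central extension of $\cB(V\oplus X)$ by $\C[r]$. Put $\xi=\eta+\sigma_2\alpha$, so that $\xi=\tilde e+U$ on $V_j$. The scalar $\chi=\alpha^\dagger\sigma_2^2\alpha$ is the same on $X$ and on $V_j$. From \eqref{rel} and \eqref{deta} we compute
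\begin{equation}\label{xi}
\begin{aligned}
(\phi\otimes\id)\Delta\xi&=(K-2\pi)+(2\pi-\chi)=K-\chi,\\
(\id\otimes\phi)\Delta\xi&=(2\pi-K)+(2\pi-u^\dagger u).
\end{aligned}
\end{equation}

For $v\in X$, the element $y\cdot v$ of $L(X)\subset\cB(V\oplus X)$ is $\xi v$. By the second formula in \eqref{xi}, its coinvariant lift is $\xi v-(\lambda-u^\dagger u)rv$. By the first, $y'(y\cdot v)=(u^\dagger u-\chi-2\lambda)v$.

Let $x\in V_j$ correspond to $v$. Identifying $X$ with $V_j$ gives a map $\cB(V\oplus X)\to B$ that sends $\xi v$ to $\xi x$. So under \eqref{FL} the element $y\cdot v$ corresponds to an element $\xi x-\kappa rx$ of $F$, for some scalar $\kappa$. Applying $y'$ gives $1-\chi-\kappa=u^\dagger u-\chi-2\lambda$. Thus $\kappa=2\lambda+1-u^\dagger u$, and this element of $F$ is $Gx$.

\smallskip
\emph{Conclusion.} By \eqref{Gr}, the largest power of $r$ in $F$ is $r^{\lambda+1}$. So $F_{2\lambda+2}=\C r^{\lambda+1}$, and the adjoint action is a nonzero pairing
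\[
V\otimes F_{2\lambda+1}\longrightarrow\C r^{\lambda+1}.
\]
The object $Z_j=F_{2\lambda+1}$ is the deepest component of $L(V_j)$. Its dual is the depth $0$ part of the dual module, which is simple. Hence $Z_j$ is simple and determines $V_j$. The pairing shows that $Z_j$ is isomorphic to some $V_i$, and $j\mapsto i$ is then a permutation of $I$. Suitable multiples of the isomorphisms $V_i\to Z_j$ give $z$.
\end{proof}

\subsection{A positive trace, and the end of the proof}

Rescaling the generators $V_i$ and the components of $z$, we may now assume that $\phi m=u_0^\dagger$ on $V\otimes V$. Then $mu_0=dr$ with $d=\dim V$. For $t>0$ let $\tau_t=\exp_*(t\phi)$. The operator $y'=(\phi\otimes\id)\Delta$ satisfies $[y',r]=1$, so $\tau_t$ factors through $\tB/(r-t)$.

On $V^{\otimes2k}$ the functional $\phi^{*k}$ is a sum of tangles, one for each way of pairing the $2k$ endpoints and ordering the pairs. Each pair is joined by an arc without self-crossings, and the arcs lie at different heights in the given order. Rotating the endpoints permutes these tangles. Hence $\tau_t$ is invariant under the cyclic rotation defined by $u_0$ and $u_0^\dagger$.

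For $a\colon X\to T(V)$, with $X\in\cC$ arbitrary, let $a^\star\colon X^*\to T(V)$ be the transpose of $a^\dagger$ with respect to $u_0$. Put
\[
\langle a,b\rangle_t=\tau_t\,m\,(a^\star\otimes b)\,\mathrm{coev}_X=\tr(a^\dagger\,\Theta_t\,b).
\]
Here $\Theta_t$ is the matrix of morphisms between the powers of $V$ obtained from $\tau_t$ by bending legs.

\begin{lem}\label{pos}
The forms $\langle\,,\rangle_t$ are positive semidefinite, and $\Theta_{s+t}=\Delta^\dagger(\Theta_s\otimes\Theta_t)\Delta$.
\end{lem}

\begin{proof}
Let $T(V)$ act on $E=\one\oplus V$ through $\id\colon V\otimes\one\to V$ and $u_0^\dagger\colon V\otimes V\to\one$. It acts on $E^{\otimes k}$ through the coproduct. The action $\mathsf x\colon V\otimes E^{\otimes k}\to E^{\otimes k}$ satisfies $\mathsf x^\dagger=(\id\otimes\mathsf x)(u_0\otimes\id)$. This is clear for $k=1$, and follows in general because $c$ is unitary and natural. So $a^\star$ acts as the adjoint of $a$.

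Scale $V$ by $\sqrt\epsilon$ and take $k=\lfloor t/\epsilon\rfloor$. The matrix coefficient of the vector $o=\one^{\otimes k}$ is $(\varepsilon+\epsilon\phi+O(\epsilon^2))^{*k}$, which tends to $\tau_t$ in each degree as $\epsilon\to0$. Thus $\langle a,b\rangle_t$ is the limit of the inner products of $a\cdot o$ and $b\cdot o$, which proves positivity. Splitting $E^{\otimes k}$ into two tensor factors gives the second assertion.
\end{proof}

These forms are Hermitian, so they descend to $\tB/(r-t)$. Write $\|a\|$ for the seminorm at $t=1$. The relation $mu_0=dr$ and the rotation invariance of $\tau_1$ give
\[
\|m(\id_V\otimes a)\|^2=d\,\|a\|^2=\|m(a\otimes\id_V)\|^2 .
\]
Hence left and right multiplication by $z$ are bounded.

Consider the morphisms $m(1-c)(\id\otimes z)$ and $(u_0^\dagger\otimes\id)c_2(\partial\otimes\id)$ from $\tB\otimes V$ to $\tB/(r-1)$. They obey the same twisted Leibniz rule, and they agree on $V\otimes V$ by Proposition \ref{inner}. So they are equal. Up to a unitary braiding and a sign, the second is obtained from $\partial$ by bending one leg. Therefore there is a constant $C$ such that
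\begin{equation}\label{bound}
\|\partial a\|\leq C\,\|a\|\qquad\text{for all }X\text{ and all }a\colon X\to\tB,
\end{equation}
where $V\otimes\tB$ carries the form $\id\otimes\Theta_1$.

Let $a\colon X\to\tB_n$ satisfy $y'a=0$. By homogeneity, $\langle a,a\rangle_{s+1}=(s+1)^n\|a\|^2$. We compare the terms linear in $s$ with those in Lemma \ref{pos}. The linear part of $\Theta_s$ consists of the identity of $V$, together with $\phi$ and $\phi^\dagger$ between degrees $2$ and $0$. The last two contribute nothing, since $y'a=0$. We obtain
\[
n\,\|a\|^2=\|\partial a\|^2 .
\]

If $n>C^2$, then $\|a\|=0$. Applying \eqref{bound} $n$ times shows that the component $\Delta_{1,\dots,1}a\colon X\to V^{\otimes n}$ vanishes, so $a$ maps to zero in $B_n$. But $\ker y'$ maps onto $B$, because $\sum_k(-r)^ky'^k/k!$ takes values in $\ker y'$ and is the identity modulo $r$. Hence $B_n=0$ for $n>C^2$. This completes the proof of Theorem \ref{main}. \qed

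\section{Applications to Nichols algebras}\label{appl}

\subsection{Coxeter groups}

Let $W$ be a finite Coxeter group. All Yetter--Drinfeld modules in this subsection are complex and finite-dimensional.

\begin{cor}
Let $V$ be any Yetter--Drinfeld module over $W$. Then $\cB(V)$ is finite-dimensional if and only if every $g\in W$ acts on $V_g$ as $-1$ and $C(V)$ is of finite type.
\end{cor}

\begin{proof}
Guralnick and Montgomery \cite{GM} proved that every simple Yetter--Drinfeld module over $W$ has indicator $1$. In particular, its support is stable under inversion. For such a support, finite-dimensionality forces $g$ to act on $V_g$ as $-1$, by \cite[Lemma 2.2]{AZ}. This says that the twist is $-1$, so Theorem \ref{main} applies.
\end{proof}

We next compute the matrix for the reflections. Let $T=\coprod_iT_i$ be their decomposition into conjugacy classes, and let $V=\C T$ with $w\cdot x=\det(w)\,wxw^{-1}$. Then $\cB(V)=\cB(T,q^-)$, and $u_i=\sum_{x\in T_i}x\otimes x$. Write $m_{xx'}$ for the order of $xx'$. Let $\varphi$ be Euler's function, and let $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$, the product being over primes.

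\begin{lem}\label{refl}
For any $x'\in T_j$ we have $\displaystyle a_{ij}=\sum_{x\in T_i}\Big(\frac3{\psi(m_{xx'})}-1\Big)$.
\end{lem}

\begin{proof}
The operators $\sigma_k$ permute $T^3$ by Hurwitz moves, and $P$ averages over orbits. So we must show that the triples with equal first two entries form a fraction $1/\psi(m)$ of the orbit of $(x,x,x')$, where $m=m_{xx'}$.

Identify the reflections of $\langle x,x'\rangle$ with $\Z/m$, so that $x=0$, $x'=1$ and $a\triangleright b=2a-b$. On triples $(a_1,a_2,a_3)$ the braid group preserves $a_1-a_2+a_3$. It acts on $(a_2-a_1,a_3-a_2)$ through the standard generators of $\mathrm{SL}_2(\Z)$. The orbit is thus the set of the $\varphi(m)\psi(m)$ vectors of order $m$ in $(\Z/m)^2$. Exactly $\varphi(m)$ of these have first coordinate zero.
\end{proof}

The list in the next statement also follows from \cite[Corollary 4.6]{CM} and \cite{AAHLRV}, together with the known finite-dimensional examples. Here both directions come from one formula.

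\begin{cor}\label{cox}
Let $W$ be irreducible, of rank $l$ and Coxeter number $h$. Then $\cB(T,q^\pm)$ is finite-dimensional if and only if $W$ is a Weyl group with $h<6$, that is, of type $A_1,\dots,A_4$ or $B_2$. Its top degree is then $2lh/(6-h)$.
\end{cor}

\begin{proof}
The two cocycles give the same Hilbert series \cite[Corollary 4.1]{CM}, so we consider $q^-$. Suppose that $W$ is a Weyl group. For $m=2,3,4,6$ we have $3/\psi(m)-1=-\cos^2(\pi/m)$, and for $m=1$ the value is $2$. Let $\vartheta_{xx'}$ be the angle between the roots of $x$ and $x'$. Lemma \ref{refl} and Schur's lemma give
\[
\sum_ia_{ij}=3-\sum_{x\in T}\cos^2\vartheta_{xx'}=3-\frac{|T|}l=3-\frac h2
\]
for every $j$. So $C(V)$ is of finite type exactly when $h<6$. Adding the equations of Theorem \ref{main} then gives $(3-h/2)\sum_jn_j=2|T|=lh$.

If $W$ is not a Weyl group, it has a parabolic subgroup of type $I_2(m)$ with $m=5$ or $m\geq7$. Then $\varphi(m)\geq4$ and $\psi(m)\geq6$. For this subgroup every column sum of the matrix is at most $2-\varphi(m)/2\leq0$. Its Nichols algebra is therefore infinite-dimensional, and it embeds in $\cB(T,q^-)$.
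\end{proof}

\begin{rem}
In types $A_1,\dots,A_4$ the top degrees are $1,4,12,40$. As noted in \cite{Majid}, these are also the numbers of indecomposable modules over the corresponding preprojective algebras, which cease to be representation-finite at $A_5$. Corollary \ref{cox} derives these numbers and this threshold on the side of Nichols algebras. It does not provide a direct link between the two kinds of algebra.
\end{rem}

\subsection{Other braided categories}

Because the top degree is an integer, the sufficiency in Theorem \ref{main} restricts the braiding of every unitary braided fusion category.

\begin{cor}
If $V$ is a fermionic simple object, then either $p(V)\leq\frac13$ or $p(V)=\frac13+\frac2{3n}$ for a positive integer $n$.
\end{cor}

Any self-dual simple object $X$ of a unitary braided fusion category $\mathcal D$ gives a fermionic one. Let $\overline{\mathcal D}$ be the complex conjugate category and $\Pi$ the odd line. Then $V_X=X\boxtimes\overline X\boxtimes\Pi$ is fermionic in $\mathcal D\boxtimes\overline{\mathcal D}\boxtimes\mathrm{sVec}$.

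\begin{cor}
Suppose that the braid group acts irreducibly on $\Hom(X,X^{\otimes3})$. Then $\cB(V_X)$ is finite-dimensional if and only if $\dim\mathrm{End}(X\otimes X)\leq2$.
\end{cor}

\begin{proof}
The space $\Hom(X,X^{\otimes3})$ has dimension $n=\dim\mathrm{End}(X\otimes X)$. Its endomorphism algebra is $\Hom(V_X,V_X^{\otimes3})$, on which the $\sigma_k$ act by conjugation, and $u_{V_X}\otimes\id$ is a multiple of a projection of rank one. By Schur's lemma the invariants are the scalars. Hence $p(V_X)=1/n$, which exceeds $1/3$ exactly when $n\leq2$.
\end{proof}

\end{document}
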